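\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Cs}{{$C^*$-algebra}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Oi}{\mathcal{O}_\infty}
\newcommand{\Ot}{\mathcal{O}_2}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{lem}{Lemma}[section]
\newtheorem{corol}[lem]{Corollary}
\newtheorem{theor}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{rema}[lem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Corona Factorization Property and finite projections]{The Corona Factorization Property, finite projections, and infinite simple $C^*$-algebras}
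\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ortega, Perera and R\o rdam characterized the Corona Factorization Property of a $\sigma$-unital \Cs{} by a condition on sequences in its Cuntz semigroup. They asked whether this condition is equivalent to the following simpler one: an element is the largest element as soon as one of its multiples is. A positive answer would make every simple \Cs{} with the Corona Factorization Property either stably finite or purely infinite.

We show that this dichotomy is false. There is a simple, separable, unital, nuclear \Cs{} $A$ in the UCT class, with the Corona Factorization Property, such that $A$ is finite and $M_2(A)$ is properly infinite. The proof uses an approximately subhomogeneous algebra whose tensor product with any unital \Cs{} has the Corona Factorization Property, and a Borsuk--Ulam argument for completely positive maps on $\Oi$.
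\end{abstract}
\maketitle

\section{Introduction}

\noindent A \Cs{} $A$ has the Corona Factorization Property when all full projections in the multiplier algebra of $A\otimes\cK$ are properly infinite. The notion comes from the work of Elliott, Kucerovsky and Ng on absorbing extensions, \cite{EK,KN}, and it is among the weakest regularity properties in use.

The main theorem of Ortega, Perera and R\o rdam in \cite{OPR} translates it, for $\sigma$-unital $A$, into a condition on sequences in the Cuntz semigroup $\Cu(A)$; see Theorem~\ref{thm:OPR} below. In \cite[Remark 2.15]{OPR} they consider a condition on single elements, in which $\infty$ denotes the largest element of the semigroup:
\begin{equation}\tag{Q}
mu=\infty \text{ for some integer } m\ge 1 \quad\Longrightarrow\quad u=\infty .
\end{equation}
They prove that (Q) implies the Corona Factorization Property, and they ask about the converse. If $A$ is simple, unital and not stably finite, then each non-zero element of $\Cu(A)$ has $\infty$ as a multiple, so (Q) says that $A$ is purely infinite. Their question therefore contains the dichotomy problem: must a simple \Cs{} with the Corona Factorization Property be stably finite or purely infinite?

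Zhang showed that the dichotomy holds in real rank zero, and this was extended to non-simple algebras of real rank zero in \cite{OPRmon}. Without regularity assumptions it fails, by R\o rdam's example in \cite{Ro}. Bosa and Petzka proved in \cite{BP} that this example does not have the Corona Factorization Property. By Zhang's theorem, neither does the recent example of real rank zero due to An, Gong and Liu, \cite{AGL}. Bosa and Petzka also found abstract semigroups which have the Corona Factorization Property and violate the dichotomy. They suggested that the same might happen for \Cs s.

Here we confirm that it does. \emph{There is a simple, separable, unital, nuclear \Cs{} $A$, satisfying the UCT and having the Corona Factorization Property, such that $A$ is finite and $M_2(A)$ is properly infinite} (Theorem~\ref{thm:main}). Thus the condition in the main theorem of \cite{OPR} is strictly weaker than (Q), even for simple nuclear algebras, for $m=2$, and for $u$ the class of the unit. Likewise, real rank zero cannot be omitted from Zhang's theorem.

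The paper is arranged as follows. Section~\ref{sec:comp} collects what we need about Cuntz comparison. In Section~\ref{sec:tensor} we build a unital \Cs{} $D$ such that $C\otimes D$ has the Corona Factorization Property for every unital $C$. Commuting order zero maps were used to obtain this property by Kirchberg and R\o rdam in \cite{KR}. The additional point here is that such maps are needed only on thin slices of a base space. This allows $D$ to sit inside an infinite tensor product of highly twisted matrix bundles. Products of that kind have been a source of counterexamples before, see \cite{HRW}.

In Section~\ref{sec:ext} we construct an extension $M$ of $\Oi$ with a unique maximal ideal, such that $M_3(M)$ is properly infinite while $M\otimes D$ is not. It acts on a Hilbert module over a space of completely positive maps on $\Oi$. A related module, over the state space of $\Ot$, is used in \cite{K1} to show that properly infinite \Cs s need not be $K_1$-injective.

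In Section~\ref{sec:hom} we produce almost multiplicative maps of $M\otimes D$ into itself which make all non-zero elements full. For this we lift a homotopy along a quasicentral approximate unit, a method that goes back to Voiculescu, \cite{Vo}, and has been developed in \cite{CS,Sh}. In Section~\ref{sec:main} we pass to a generalized inductive limit in the sense of Blackadar and Kirchberg, \cite{BK}, and prove the main theorem.

\section{Comparison in the Cuntz semigroup}\label{sec:comp}

\noindent Throughout, ideals are closed and two-sided, tensor products are minimal, homomorphisms preserve adjoints, and paths of maps are point-norm continuous. We abbreviate ``unital completely positive'' to ucp.

Let $C$ be a unital \Cs{} and put $M_\infty(C)=\bigcup_n M_n(C)$. We write $\precsim$ for Cuntz subequivalence, $\la y\ra$ for the class of $y$ in $\Cu(C)$, and $\ll$ for compact containment. For $y\in M_\infty(C)^+$, the relation $1\precsim y$ holds if and only if $v^*yv$ is invertible for some column $v$ over $C$, and one can then arrange that $v^*yv=1$. We have $\la 1\ra\ll\la 1\ra$. If $a$ and $b$ are positive and $\|a-b\|<\ep$, then
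\begin{equation}\label{eq:cut}
(a-\ep-\delta)_+\precsim (b-\delta)_+ \qquad (\delta\ge 0).
\end{equation}

An increasing sequence $\{x_n\}$ in $\Cu(C)$ is called full if, whenever $y'\ll y$, the element $y'$ is dominated by a multiple of some $x_n$. The following is \cite[Theorem 5.11]{OPR}.

\begin{theor}[Ortega, Perera and R\o rdam]\label{thm:OPR}
For a $\sigma$-unital \Cs{} $C$, the Corona Factorization Property is equivalent to the following condition on $\Cu(C)$. If $\{x_n\}$ is a full sequence, if $x'\ll x_1$, and if $x_n\le my_n$ for a fixed integer $m$ and all $n$, then $x'\le y_1+\cdots+y_k$ for some $k$.
\end{theor}

\begin{defi}
An element $y\in M_\infty(C)^+$ is \emph{$m$-full in} the unital \Cs{} $C$ if $\la 1\ra\le m\la y\ra$ in $\Cu(C)$.
\end{defi}

\begin{lem}\label{lem:crit}
Let $C$ be unital. Suppose that, whenever $m$ is a power of $2$ and $y_1,y_2,\dots$ are $m$-full in $C$, there is $k$ with $1\precsim y_1\oplus\cdots\oplus y_k$. Then $C$ has the Corona Factorization Property.
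\end{lem}

\begin{proof}
Let $x'$, $x_n$, $y_n$ and $m$ be as in Theorem~\ref{thm:OPR}. There is an integer $c$ such that $\la 1\ra\le cx_n\le cmy_n$ for all large $n$. Let $m'\ge cm$ be a power of $2$. Since $\la1\ra$ is compact, each such $y_n$ dominates the class of an $m'$-full element. Every tail of $\{y_n\}$ therefore has a finite sum that dominates $\la1\ra$. As $x'$ is dominated by a multiple of $\la1\ra$, the condition of Theorem~\ref{thm:OPR} holds.
\end{proof}

\noindent By an order zero map we mean a completely positive map that preserves orthogonality, see \cite{WZ}. The idea of the next lemma is taken from \cite{KR}.

\begin{lem}\label{lem:cone}
Let $C\subseteq C'$ be a unital inclusion, and let $\varphi\colon M_m\to C'$ be an order zero map whose range commutes with $C$. If $y_1,\dots,y_m$ are $m$-full in $C$, then
\[
\la\varphi(1)\ra\le\sum_{j=1}^m\la y_j\varphi(1)\ra \quad\text{in } \Cu(C').
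\]
\end{lem}

\begin{proof}
The elements $y_j\varphi(e_{ii})$, $1\le i\le m$, are pairwise orthogonal and Cuntz equivalent, and so are the elements $\varphi(e_{ii})$. A column over $C$ that witnesses $m$-fullness of $y_j$ commutes with $\varphi(e_{11})$. Hence
\[
\la\varphi(e_{jj})\ra=\la\varphi(e_{11})\ra\le m\la y_j\varphi(e_{11})\ra=\la y_j\varphi(1)\ra .
\]
Now sum over $j$.
\end{proof}

\noindent A linear map $\Phi$ is \emph{$(X,\ep)$-multiplicative} if $\|\Phi(xx')-\Phi(x)\Phi(x')\|\le\ep$ for all $x,x'\in X$. Maps are applied to matrices entrywise.

\begin{lem}\label{lem:robust}
Let $C$ be separable and unital, let $y\in M_\infty(C)^+$, and suppose that $1\precsim (y-3)_+$. There are a finite set $X\subseteq C$ and $\ep>0$ such that $1\precsim(\Phi(y)-3)_+$ for every $(X,\ep)$-multiplicative ucp map $\Phi$ from $C$ into a unital \Cs.
\end{lem}

\begin{proof}
Otherwise there are asymptotically multiplicative ucp maps $\Phi_n\colon C\to C_n$ for each of which the conclusion fails. They define a unital homomorphism $C\to\prod C_n/\bigoplus C_n$. If $v^*(y-3)_+v=1$, it follows that $\Phi_n(v)^*(\Phi_n(y)-3)_+\Phi_n(v)$ is invertible for large $n$. This is a contradiction.
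\end{proof}

\section{The Corona Factorization Property for tensor products}\label{sec:tensor}

\noindent This section works for any sequence $n_1,n_2,\dots$ of positive integers. The sequence will be specified in \eqref{eq:ni}.

Let $U=\bigotimes_{j\ge1}M_2$, and let $U_l\cong M_{2^l}$ be the product of the first $l$ factors, with $U_0=\C$. The compact group $G=\prod_{i\ge1}\Z/2$ acts on $U$ as follows: the generators $g_{2j-1}$ and $g_{2j}$ act on the $j$th factor by conjugation with
\[
\begin{pmatrix}0&1\\1&0\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\]
respectively, and they fix the other factors. The subgroup $\prod_{i>2l}\Z/2$ has fixed point algebra $U_l$. Let $G_l$ be the subgroup generated by $g_1,\dots,g_{2l}$.

Let $g_i$ act antipodally on the sphere $S^{n_i}$ and trivially on the spheres with other indices. Let $\cT^{(j)}$ be the algebra of continuous functions $S^{n_{2j-1}}\times S^{n_{2j}}\to M_2$ that are equivariant for $g_{2j-1}$ and $g_{2j}$. Put
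\[
\cT=\bigotimes_{j\ge1}\cT^{(j)},\qquad \Sigma_a=\prod_{i\le 2a}S^{n_i},\qquad \cT_a=\bigotimes_{j\le a}\cT^{(j)}=C(\Sigma_a,U_a)^{G_a}.
\]

A \emph{block of length $r$} is a tensor product $B$ of $r$ of the factors $\cT^{(j)}$. It is the section algebra of a locally trivial $M_{2^r}$-bundle over a product of real projective spaces. For each block we fix a finite partition of unity $t_1,\dots,t_{k(B)}$ on the base, subordinate to trivializing open sets, and regard the $t_i$ as central elements of $B$. If $m$ divides $2^r$, then the trivializations give order zero maps
\begin{equation}\label{eq:phi}
\varphi_i\colon M_m\to B,\qquad \varphi_i(1)=t_i\qquad (1\le i\le k(B)).
\end{equation}

\begin{defi}\label{def:D}
For $r=1,2,\dots$ in turn, choose a block $B_0$ of length $r$, with partition of unity $t_1,\dots,t_k$, and then $k$ further blocks $B_1,\dots,B_k$ of length $r$. No factor $\cT^{(j)}$ is to be used twice in the whole process. Put
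\[
D_r=C^*(B_0,\,t_1B_1,\dots,t_kB_k)\subseteq B_0\otimes B_1\otimes\cdots\otimes B_k .
\]
Let $D_{\le r}=D_1\otimes\cdots\otimes D_r$, and let $D=\bigotimes_{r\ge1}D_r$.
\end{defi}

\noindent Each $D_r$ is separable, unital and subhomogeneous, and $D$ is a unital subalgebra of $\cT$.

\begin{prop}\label{prop:slice}
Suppose that $m$ divides $2^r$. There is an integer $K=K(m,r)$ with the following property. Let $C$ and $C'$ be unital \Cs s and put $P=C\otimes D_r\otimes C'$. If $y_1,\dots,y_m$ are $m$-full in $C$, and $y_{m+1},\dots,y_K$ are $m$-full in $P$, then $1\precsim y_1\oplus\cdots\oplus y_K$ in $P$.
\end{prop}

\begin{proof}
In the notation of Definition~\ref{def:D}, put $K=m+m\sum_{i=1}^k k(B_i)$. Divide $y_{m+1},\dots,y_K$ into $k$ groups, the $i$th having $mk(B_i)$ members, and let $Y_i$ be the direct sum of the $i$th group.

Fix $i\in\{1,\dots,k\}$, and put
\[
P_i=C\otimes C^*(B_0,\,t_lB_l : l\ne i)\otimes C',\qquad \widetilde P_i=P_i\otimes B_i,\qquad I_i=\overline{t_i\widetilde P_i}.
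\]
Then $I_i$ is an ideal of $\widetilde P_i$, and $P=P_i+I_i$. Consequently the images of $P$ and $B_i$ in $\widetilde P_i/I_i$ commute. Apply Lemma~\ref{lem:cone} in this quotient to each of the $k(B_i)$ order zero maps \eqref{eq:phi} of the block $B_i$, using $m$ members of the $i$th group each time. Adding the inequalities gives $1\precsim Y_i$ in $\widetilde P_i/I_i$. So there is a column $v$ over $\widetilde P_i$ with $v^*Y_iv-1\in I_i$.

Choose a self-adjoint $x\in \widetilde P_i$ with $\|v^*Y_iv-1-t_ix\|\le1/4$, and then $\ep_i>0$ with $\ep_i\|x\|\le1/4$. Let $c=f(t_i)$, where $f\ge0$ is continuous and vanishes outside $(0,\ep_i)$. Then
\[
(vc)^*Y_i(vc)\ge\tfrac12c^2 .
\]
Since $f(0)=0$, the entries of $vc$ belong to $I_i\subseteq P$. Hence $c\precsim Y_i$ in $P$.

Now take $0<\ep<\min\{1/k,\ep_1,\dots,\ep_k\}$. For each $i$ choose $c_i=f_i(t_i)\precsim Y_i$ as above, with $f_i(\ep)=1$, and put
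\[
d_i=(t_i-\ep)_+\prod_{l<i}(\ep-t_l)_+ .
\]
The $d_i$ are central and pairwise orthogonal. The function $\sum_i(c_i+d_i)$ has no zeros. Indeed, at each point some $t_i$ exceeds $\ep$; and if no $t_l$ equals $\ep$ there, then $d_i>0$ for the first such $i$.

Finally, apply Lemma~\ref{lem:cone} to $C\subseteq P$ and the maps $d_i\varphi_i$, where $\varphi_i$ are the maps \eqref{eq:phi} for $B_0$. As $d_it_i$ is Cuntz equivalent to $d_i$, we get $\la d_i\ra\le\sum_{j\le m}\la y_jd_i\ra$. By orthogonality, $\sum_i\la y_jd_i\ra\le\la y_j\ra$. Therefore
\[
\la1\ra\le\sum_{i=1}^k\la d_i\ra+\sum_{i=1}^k\la c_i\ra\le\sum_{j=1}^m\la y_j\ra+\sum_{i=1}^k\la Y_i\ra. \qedhere
\]
\end{proof}

\begin{corol}
For every unital \Cs{} $C$, the algebra $C\otimes D$ has the Corona Factorization Property.
\end{corol}

\begin{proof}
Let $m$ be a power of $2$ and let $y_1,y_2,\dots$ be $m$-full in $C\otimes D$. Approximate $y_1,\dots,y_m$ and the columns witnessing their $m$-fullness, and use \eqref{eq:cut}. For some $r$ with $2^r\ge m$, this gives elements $y_j'\precsim y_j$, $j\le m$, that are $m$-full in $C\otimes D_{\le r-1}$. Now Proposition~\ref{prop:slice} and Lemma~\ref{lem:crit} apply.
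\end{proof}

\section{Proper infiniteness and an extension of $\Oi$}\label{sec:ext}

\noindent Let $s_1,s_2,\dots$ be the standard generators of $\Oi$, and let $b_0=1,b_1,b_2,\dots$ be a dense sequence in $\Oi$. For $l\ge0$ put $\nu_l=(l+1)2^l+1$ and
\[
F_l=\{\,b_i^*b_{i'},\ b_i^*s_js_j^*b_{i'} \;:\; 0\le i,i'\le l,\ 1\le j\le\nu_l\,\}.
\]
These finite sets increase, they contain $1$, and their union is dense. From now on the dimensions of the spheres in Section~\ref{sec:tensor} are
\begin{equation}\label{eq:ni}
n_i=2^i\sum_{0\le l<i/2}|F_l| .
\end{equation}

Let $Y$ be the set of ucp maps $\psi\colon\Oi\to U$ such that $\psi(F_l)\subseteq U_l$ for all $l\ge0$. It is convex, and it is compact and metrizable in the point-norm topology because each $U_l$ is finite dimensional. It contains all states of $\Oi$, and $G$ acts on it by composition. Put
\[
\cC=\{f\in C(Y,U) : f(g\circ\psi)=g(f(\psi))\text{ for all }g\in G,\ \psi\in Y\}.
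\]
Let $\cC_l$ consist of those $f\in\cC$ for which $f(\psi)$ depends only on $\psi|_{F_l}$.

\begin{lem}\label{lem:C}
The algebras $\cC_l$ increase and have dense union in $\cC$. Each $f\in\cC_l$ has the form $f(\psi)=\tilde f(\psi|_{F_l})$ for a continuous $G_l$-equivariant map $\tilde f\colon U_l^{F_l}\to U_l$. In particular, $\cC_l$ is subhomogeneous.
\end{lem}

\begin{proof}
Functions depending only on some $\psi|_{F_l}$ are dense in $C(Y,U)$ by the Stone--Weierstrass theorem, and averaging over $G$ preserves this property. If $g\in\prod_{i>2l}\Z/2$, then $g\circ\psi$ and $\psi$ agree on $F_l$. So each $f\in\cC_l$ takes values in $U_l$. It descends to a continuous function on a compact subset of $U_l^{F_l}$. Extend this function by Tietze's theorem and average over $G_l$.
\end{proof}

\noindent Define a ucp map $\Psi\colon\Oi\to\cC$ by $\Psi(b)(\psi)=\psi(b)$. The KSGNS construction, \cite[Chapter 5]{La}, gives a Hilbert $\cC$-module $E$, a unital inclusion $\Oi\subseteq\cL(E)$, and a vector $\xi\in E$, such that $\la\xi,b\xi\ra=\Psi(b)$ and $\Oi\xi\cC$ has dense span. Write $\theta_{\eta,\eta'}=\eta\la\eta',\cdot\,\ra$, and put
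\[
J=\cK(E),\qquad N=\Oi+J,\qquad z=\theta_{\xi,\xi},\qquad p=1-z .
\]
Then $z$ and $p$ are projections. The algebra $N$ is separable and nuclear, since $J$ is Morita equivalent to $\cC$.

Let $\omega\in Y$ be the vacuum state of the Fock representation of $\Oi$ on $H_\omega$. Its cyclic vector $\xi_\omega$ satisfies $s_j^*\xi_\omega=0$ for all $j$. As $G$ fixes $\omega$, evaluation at $\omega$ is a character of $\cC$. Localizing $E$ at this character gives a representation $\pi_\omega$ of $N$ on $H_\omega$. It extends the Fock representation, maps $J$ into the compact operators, and maps $z$ to the projection onto $\C\xi_\omega$. Hence $\Oi\cap J=0$. Let $\rho\colon N\to\Oi$ be the quotient map.

We shall use the following way of defining homomorphisms on $N$. Let $\vartheta\colon\cC\to\cC'$ be a unital homomorphism, let $E'$ be a Hilbert $\cC'$-module with a unital action of $\Oi$ by adjointable operators, and let $\zeta\in E'$ satisfy $\la\zeta,b\zeta\ra=\vartheta(\Psi(b))$ for all $b$. Then there is a unital homomorphism $N\to\Oi+\cK(E')$ given by
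\begin{equation}\label{eq:univ}
c+\theta_{c'\xi f,\,c''\xi}\ \longmapsto\ c+\theta_{c'\zeta\vartheta(f),\,c''\zeta}\qquad(c,c',c''\in\Oi,\ f\in\cC).
\end{equation}
Indeed, $b\xi f\mapsto b\zeta\vartheta(f)$ extends to a map $E\to E'$ that transforms inner products by $\vartheta$. Such a map induces a homomorphism $\cK(E)\to\cK(E')$, see \cite[Lemma 2.2]{KPW}, and this homomorphism is an $\Oi$-bimodule map.

\begin{lem}\label{lem:local}
We have $1\precsim p\oplus p$ in $N$, and every proper ideal of $N$ is contained in $J$.
\end{lem}

\begin{proof}
Put $h_l=\sum_{i=0}^lb_izb_i^*$. We claim that
\begin{equation}\label{eq:sparse}
\sum_{j=1}^{\nu_l}s_j^*\,h_l(h_l+\ep)^{-1}s_j\le\nu_l-1\qquad(l\ge0,\ \ep>0).
\end{equation}
Let $x\colon\cC^{l+1}\to E$ be the row $(b_0\xi,\dots,b_l\xi)$, and put $v=x(x^*x+\ep)^{-1/2}$. Then $h_l=xx^*$ and $h_l(h_l+\ep)^{-1}=vv^*$. The localizations of $\cL(E)$ at the evaluations $\cC\to U$ are jointly faithful, so we may localize at a point $\psi\in Y$. There the norm of $s_j^*vv^*s_j$ equals the norm of the matrix $(v^*s_js_j^*v)(\psi)$. By the definition of $F_l$, these matrices, for $j\le\nu_l$, belong to $M_{l+1}(U_l)\cong M_{\nu_l-1}$. They are positive and their sum is at most $1$. The sum of their norms is thus at most the sum of their unnormalized traces, which is at most $\nu_l-1$. This proves \eqref{eq:sparse}.

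Taking $l=0$ and letting $\ep\to0$ gives $s_1^*ps_1+s_2^*ps_2\ge1$, so $1\precsim p\oplus p$.

Suppose that a proper ideal is not contained in $J$. As $\Oi$ is simple, $J$ maps onto the corresponding non-zero quotient of $N$. No $h_l$ is invertible in this quotient, for otherwise \eqref{eq:sparse} would give $\nu_l\le\nu_l-1$ as $\ep\to0$. Since the $h_l$ increase, compactness gives a state of the quotient that annihilates all of them. It annihilates $bzb^*$ for every $b\in\Oi$, and hence $\Oi zJ$, which has dense span in $J$. So the state is zero, which is absurd.
\end{proof}

\noindent The operators $\pi_\omega(ps_jp)=\pi_\omega(s_jp)$ are isometries on $\pi_\omega(p)H_\omega$ with orthogonal ranges. They define a representation $\sigma$ of $\Oi$ with $\sigma(1)=\pi_\omega(p)$. Put
\[
M=\{x\in pNp:\pi_\omega(x)=\sigma(\rho(x))\},\qquad I=pJp\cap\ker\pi_\omega .
\]
Then $M$ is a \Cs{} with unit $p$, and it contains each $ps_jp$. We thus have an extension of separable nuclear \Cs s
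\[
0\longrightarrow I\longrightarrow M\stackrel{\rho}{\longrightarrow}\Oi\longrightarrow0 .
\]
Note that $I$ is also an ideal of $pNp$.

\begin{lem}\label{lem:M}
The algebra $I$ has no non-zero unital quotient, $M_3(M)$ is properly infinite, and $M$ satisfies the UCT.
\end{lem}

\begin{proof}
A surjection of $I$ onto a unital algebra extends to $pNp$. The kernel of the extension contains an element $p-x$ with $x\in I$. By Lemma~\ref{lem:local} this element is full in $N$, and so in $pNp$. The quotient is therefore zero.

Let $v$ be the row $(ps_1p,\dots,ps_6p)$ over $M$. Then $v^*v=1_6+x$ in $M_6(M)$, with $x=x^*\in M_6(I)$. Hence $6\la p\ra\le\la p\ra+\la|x|\ra$ in $\Cu(M)$. As $N$ is properly infinite, Lemma~\ref{lem:local} gives $|x|\precsim p\oplus p$ in $pNp$. Multiplying the implementing matrices on the right by high roots of $|x|$, we may take them over $I$. So the relation also holds in $M$, and $6\la p\ra\le3\la p\ra$.

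Being hereditary in $J$, the algebra $I$ is stably isomorphic to an ideal of $\cC$. That ideal is an inductive limit of type I algebras by Lemma~\ref{lem:C}. Thus $I$ and $\Oi$ belong to the bootstrap class, and so does $M$.
\end{proof}

\noindent We turn to the topological obstruction. Give $U_a$ the scalar product and the norm $\|\cdot\|_2$ defined by its normalized trace $\tr$.

\begin{lem}\label{lem:BU}
Let $a\ge1$, let $V_1$ and $V_2$ be finite dimensional orthogonal representations of $G_a$, and let $V_3=\bigoplus_{0\le l<a}(U_a\ominus U_l)^{F_l}$. Let $S$ be the unit sphere of $\R\oplus V_1$, let $\mathbb{B}$ be a closed ball about $0$ in $V_2$, and put $W=\Sigma_a\times S\times\mathbb{B}$. Let $\Gamma=G_a\times\Z/2$. Here $G_a$ acts trivially on $\R$, and the additional generator acts as $-1$ on $\R\oplus V_1$ and trivially on $\Sigma_a$, $V_2$ and $V_3$.

Suppose that $\phi_i\colon W\to V_i$, $i=1,2,3$, are continuous and $\Gamma$-equivariant, and that $\phi_2$ takes values in the interior of $\mathbb{B}$. Then there is $w=(x,\lambda,u,\gamma)\in W$ with
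\[
\phi_1(w)=u,\qquad\phi_2(w)=\gamma,\qquad\phi_3(w)=0 .
\]
\end{lem}

\begin{proof}
Define the index of a non-trivial character $\chi$ of $G_a$ to be the largest $i$ with $\chi(g_i)=-1$. The tensor products of Pauli matrices form a basis of $U_a$ in which each character occurs exactly once, and $U_a\ominus U_l$ is spanned by the basis elements of index greater than $2l$. There are $2^{i-1}$ characters of index $i$. So $V_3$ is a sum of non-trivial real one-dimensional representations, and by \eqref{eq:ni} exactly $n_i$ of them have index $i$, for $1\le i\le2a$. In particular $\dim W=\dim(V_1\oplus V_2\oplus V_3)$.

Write $x_i=(x_{i,0},\dots,x_{i,n_i})\in S^{n_i}$. Define $\tau\colon\Sigma_a\to V_3$ by letting its coordinate in the $k$th summand of index $i$, with character $\chi$, be
\[
x_{i,k}\prod_{j<i,\ \chi(g_j)=-1}x_{j,0}\qquad(1\le k\le n_i).
\]
This map is equivariant. Induction on $i$ shows that $\tau(x)=0$ precisely when every $x_i$ is $(\pm1,0,\dots,0)$. At these points the derivative of $\tau$, in the coordinates $x_{i,k}$ with $k\ge1$, is diagonal with entries $\pm1$. Hence the zeros of
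\[
w\mapsto(u,\gamma,\tau(x))
\]
are non-degenerate and form a single $\Gamma$-orbit.

The group $\Gamma$ acts freely on $W$. Equivariant maps $W\to V_1\oplus V_2\oplus V_3$ are therefore sections of a vector bundle over the compact manifold $W/\Gamma$, and the rank of the bundle equals the dimension of the manifold. A section without zeros on the boundary has a mod $2$ intersection number with the zero section. This number is invariant under homotopies of such sections, see \cite[Chapter 5]{Hi}, and for the section above it is $1$. Along the linear homotopy to
\[
w\mapsto(u-\phi_1(w),\,\gamma-\phi_2(w),\,\phi_3(w)),
\]
the second coordinate does not vanish on $\partial W$. So the latter map has a zero.
\end{proof}

\begin{prop}\label{prop:finite}
The unit of $M\otimes D$ is not properly infinite.
\end{prop}

\begin{proof}
Suppose that it is. Then $p\otimes1$ is properly infinite in $N\otimes\cT$. By Lemma~\ref{lem:local} there is an isometry $v\in N\otimes\cT$ with
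\begin{equation}\label{eq:zv}
(z\otimes1)v=0 .
\end{equation}
Approximate $v$ by an element of some $N\otimes\cT_a$, multiply on the left by $p\otimes1$, and take the polar part. This allows us to assume that $v\in N\otimes\cT_a$. After increasing $a\ge1$, Lemma~\ref{lem:C} gives an element
\[
v'=\sum_{k=1}^K\big(c_k+\theta_{c_k'\xi f_k,\,c_k''\xi}\big)\otimes\alpha_k,\qquad\|v-v'\|<\tfrac14,
\]
with $c_k,c_k',c_k''\in\Oi$, $f_k\in\cC_a$ and $\alpha_k\in\cT_a$. Let $\tilde f_k$ be as in that lemma. We shall find a representation in which $v'$ maps a unit vector almost into the range of $z\otimes1$.

\smallskip
\emph{Step 1: Representations.} Let $\cH$ be a Hilbert $U_a$-module with a unital action of $\Oi$. It is a Hilbert space for the scalar product $\tr\la\cdot,\cdot\ra$, whose norm we denote by $\|\cdot\|_2$. The algebra $\Oi\otimes U_a$ acts on this Hilbert space by $(b\otimes c)\eta=b\eta c^{T}$, where $c^T$ is the transpose. Transposition commutes with $G_a$. Conversely, every unital representation of $\Oi\otimes U_a$ arises in this way. In particular, a state $\varphi$ of $\Oi\otimes U_a$ gives a module $\cH_\varphi$ and a vector $\xi_\varphi$ with
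\begin{equation}\label{eq:gns}
\tr(\la\xi_\varphi,b\xi_\varphi\ra c)=\varphi(b\otimes c^T).
\end{equation}

Let $x\in\Sigma_a$, and let $\zeta\in\cH$ be such that $\psi=\la\zeta,\cdot\,\zeta\ra$ belongs to $Y$. Evaluation at $\psi$ maps $\cC$ into $U_a$, because $\prod_{i>2a}\Z/2$ fixes $\psi$. So \eqref{eq:univ} defines an action of $N$ on $\cH$. It commutes with the action $\eta\mapsto\eta\alpha(x)^T$ of $\cT_a$. We obtain a unital representation $\pi$ of $N\otimes\cT_a$ with $\pi(z\otimes1)\zeta=\zeta$ and
\begin{equation}\label{eq:piv}
\pi(v')\eta=\sum_kc_k\eta\,\alpha_k(x)^T+\sum_kc_k'\zeta\,\tilde f_k(\psi|_{F_a})\la c_k''\zeta,\eta\ra\alpha_k(x)^T .
\end{equation}

Put $\cH_0=H_\omega\otimes U_a$ and $\Omega=\xi_\omega\otimes1$, and define
\[
\eta_x=\sum_kc_k\Omega\,\alpha_k(x)^T\in\cH_0 .
\]
Since $(\rho\otimes\id)(v)$ is an isometry, $\|\eta_x\|_2\ge3/4$. The group $G_a$ acts on $\cH_0$ through the second factor. It fixes $\Omega$, and $\eta_{gx}=g\eta_x$.

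\smallskip
\emph{Step 2: A family of linear equations.} We use the notation of Lemma~\ref{lem:BU}, with $V_1=U_a^K$ and $V_2=U_a^{F_a}$. If $\|\zeta\|_2=1$, in any module $\cH$, then $\|\la\zeta,b\zeta\ra\|\le2^a\|b\|$. We can thus choose $\mathbb{B}$ so that its interior contains all the corresponding tuples $(\la\zeta,b\zeta\ra)_{b\in F_a}$.

For $w=(x,\lambda,u,\gamma)\in W$, let $L_w\in\Oi\otimes U_a$ be the element that acts in every module by
\[
L_w\eta=\lambda\eta-\sum_kc_k'\eta\,\tilde f_k(\gamma)u_k\alpha_k(x)^T .
\]
It depends continuously on $w$. We have $L_{gw}=(\id\otimes g)(L_w)$ for $g\in G_a$, and the additional generator of $\Gamma$ changes the sign of $L_w$. Put $\mu(w)=\|L_w^{-1}\|^{-1}$ if $L_w$ is invertible, and $\mu(w)=0$ otherwise. The function $\mu$ is continuous and $\Gamma$-invariant.

When $u=0$ we have $L_w=\pm1$. By compactness there is $\ep>0$ such that
\begin{equation}\label{eq:small}
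\|u\|_2\le\ep\quad\Longrightarrow\quad\mu(w)\ge\tfrac12 .
\end{equation}
Choose $\kappa\ge1$ with $(\sum_k\|c_k''\|^2)^{1/2}\le\ep\kappa$, and put $\delta=1/(12\kappa)$.

If $\mu(w)>0$, then $\mu(w)^2$ is the least point of the spectrum of $L_w^*L_w$, so some state takes this value on $L_w^*L_w$. A partition of unity now gives a continuous family $(\varphi_w)_{w\in W}$ of states of $\Oi\otimes U_a$ such that
\begin{equation}\label{eq:kernel}
\varphi_w(L_w^*L_w)\le9\delta^2\quad\text{whenever }\delta\le\mu(w)\le2\delta .
\end{equation}
Let $\Gamma$ act on $U_a$ through $G_a$. Replacing $\varphi_w$ by the average of $\varphi_{gw}\circ(\id\otimes g)$ over $g\in\Gamma$ preserves \eqref{eq:kernel}. So we may assume that $\varphi_{gw}\circ(\id\otimes g)=\varphi_w$.

Choose continuous functions $\chi_1,\chi_2\colon[0,\infty)\to[0,1]$ as follows: $\chi_1$ is $0$ near $0$ and is $1$ on $[\delta,\infty)$, while $\chi_2$ is $1$ on $[0,\delta]$ and is $0$ on $[2\delta,\infty)$. Put
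\[
\tilde\zeta_w=\chi_1(\mu(w))L_w^{-1}\eta_x\ \oplus\ \kappa\chi_2(\mu(w))\xi_{\varphi_w}\ \in\ \cH_0\oplus\cH_{\varphi_w},
\]
where the first summand is $0$ if $\mu(w)=0$, and put $r_w=\|\tilde\zeta_w\|_2$. Regard $\Omega$ and $\eta_x$ as vectors in this direct sum. Then
\begin{align}
\mu(w)\le\delta\quad&\Longrightarrow\quad r_w\ge\kappa,\label{eq:big}\\
\mu(w)\ge\delta\quad&\Longrightarrow\quad\|L_w\tilde\zeta_w-\eta_x\|_2\le3\kappa\delta=\tfrac14.\label{eq:solve}
\end{align}
In both cases $r_w>0$, so we can define $\zeta_w=\tilde\zeta_w/r_w$.

\smallskip
\emph{Step 3: Choosing the parameters.} Let $\mathbb{E}_l$ be the orthogonal projection of $U_a$ onto $U_l$, and define
\begin{gather*}
\phi_1(w)=\big(r_w^{-1}\la c_k''\zeta_w,\Omega\ra\big)_{k\le K},\qquad
\phi_2(w)=\big(\la\zeta_w,b\zeta_w\ra\big)_{b\in F_a},\\
\phi_3(w)=\big(\gamma_b-\mathbb{E}_l\gamma_b\big)_{l<a,\ b\in F_l}.
\end{gather*}
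The first summand of $\tilde\zeta_w$ is continuous in $w$, is $G_a$-equivariant, and changes sign under the additional generator. The second summand is orthogonal to $\cH_0$ and enters only through the inner products \eqref{eq:gns}. These are continuous, $G_a$-equivariant, and invariant under the additional generator. Thus the $\phi_i$ satisfy the hypotheses of Lemma~\ref{lem:BU}. Let $w$ be a point given by that lemma.

Put $\psi=\la\zeta_w,\cdot\,\zeta_w\ra$, a completely positive map into $U_a$. Then $\gamma=\psi|_{F_a}$, and $\psi(F_l)\subseteq U_l$ for all $l$. In particular $\psi(1)$ is a scalar, and it has trace $1$. So $\psi\in Y$.

Since $\la\Omega,\Omega\ra=1$, the equation $u=\phi_1(w)$ gives $\|u_k\|_2\le\|c_k''\|/r_w$. If $\mu(w)\le\delta$, then \eqref{eq:big} yields $\|u\|_2\le\ep$, contradicting \eqref{eq:small}. Hence \eqref{eq:solve} applies.

Let $\pi$ be the representation of Step 1 associated with $x$ and $\zeta_w$. Substituting $\la c_k''\zeta_w,\Omega\ra=r_wu_k$ in \eqref{eq:piv} gives
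\[
\pi(v')\Omega=\eta_x+(\lambda-L_w)\tilde\zeta_w .
\]
It follows that $\|\pi(v)\Omega-\lambda\tilde\zeta_w\|_2\le1/2$. But $\pi(v)\Omega$ is a unit vector, and by \eqref{eq:zv} it is orthogonal to $\zeta_w$. This is a contradiction.
\end{proof}

\section{Homotopies and approximate endomorphisms}\label{sec:hom}

\noindent For the rest of the paper put
\[
R=M\otimes D,\qquad R_r=M\otimes D_{\le r},\qquad\bar\rho=\rho\otimes\id\colon R\to\Oi\otimes D .
\]
We shall deform the identity map of $R$ so that all non-zero elements become full. The deformation has to preserve each $R_r$, since the bound in Proposition~\ref{prop:slice} depends on $r$.

\begin{lem}\label{lem:full}
If $x\in R$ and $\bar\rho(x)$ is full, then $x$ is full.
\end{lem}

\begin{proof}
The kernel $I\otimes D$ of $\bar\rho$ maps onto the quotient of $R$ by the ideal that $x$ generates. If $\{e_n\}$ is an approximate unit of $I$, then the images of $e_n\otimes1$ converge in norm to the unit of the quotient. So the image of $I\otimes1$ contains this unit. By Lemma~\ref{lem:M} the quotient is zero.
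\end{proof}

\noindent We use two theorems of Kirchberg, see \cite{KP}: a separable unital nuclear \Cs{} $C$ embeds unitally into $\Ot$, and $C\otimes\Ot\cong\Ot$ if $C$ is also simple. We also use that $\Oi\otimes\Oi\cong\Oi$. A homomorphism is \emph{full} if it sends non-zero elements to full elements.

\begin{theor}[Kirchberg, Phillips, Gabe]\label{thm:uniq}
Let $C$ and $C'$ be separable, unital and nuclear, with $C'\cong C'\otimes\Oi$ and $K_1(C')=0$. Two unital full homomorphisms $C\to C'$ with the same $KK$-class are homotopic.
\end{theor}

\noindent Indeed, they are asymptotically unitarily equivalent by \cite[Theorem B]{Ga}, and the unitary group of $C'$ is connected, as its group of components is $K_1(C')$ by \cite[Section 2.1]{Ph}. The conditions on $K_1$ and $KK$ are automatic when $C'\cong C'\otimes\Ot$.

\begin{lem}\label{lem:homM}
The homomorphism $\rho\otimes1\colon M\to\Oi\otimes\Ot$ is homotopic to an injective homomorphism.
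\end{lem}

\begin{proof}
Put $E'=E\oplus(H_\omega\otimes\cC)$. For $t\in[0,1]$ define $\zeta_t\in E'$ and $\vartheta_t\colon\cC\to\cC$ by
\[
\zeta_t=\sqrt t\,\xi\oplus\sqrt{1-t}\,(\xi_\omega\otimes1),\qquad\vartheta_t(f)(\psi)=f(t\psi+(1-t)\omega).
\]
Then $\la\zeta_t,b\zeta_t\ra=\vartheta_t(\Psi(b))$. So \eqref{eq:univ} gives a path of homomorphisms $\pi_t$ from $N$ into the separable nuclear algebra $N'=\Oi+\cK(E')$. Its endpoints are
\[
\pi_0(x)=\rho(x)\oplus(\pi_\omega(x)\otimes1),\qquad\pi_1(x)=x\oplus(\pi_\omega(\rho(x))\otimes1).
\]
Thus $\pi_1$ is injective, and by the definition of $M$ the restriction $\pi_0|_M$ factors through $\rho$.

Conjugating by a path of unitaries in $N'$ that starts at $1$, we may assume that $\pi_t(p)=\pi_0(p)$ for all $t$. Embed $\pi_0(p)N'\pi_0(p)$ unitally into $\Oi\otimes\Ot\cong\Ot$. We obtain a homotopy between an injective homomorphism on $M$ and $\iota\circ\rho$, for some unital $\iota\colon\Oi\to\Oi\otimes\Ot$. By Theorem~\ref{thm:uniq}, $\iota$ is homotopic to $\id\otimes1$.
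\end{proof}

\begin{lem}\label{lem:homD}
The homomorphism $\id\otimes1\colon D_r\to D_r\otimes\Ot$ is homotopic to an injective homomorphism with range in $1\otimes\Ot$.
\end{lem}

\begin{proof}
We first prove the same statement for a block $B$. The product $H$ of the groups $SO(n_i+1)$ belonging to its spheres acts on $B$, by automorphisms $\beta_h$, and it acts transitively on the base space. As $H$ is a compact connected manifold, there is a continuous surjection $c\colon[0,1]\to H$ with $c(0)=1$. Embed $C[0,1]$ unitally into $\Ot$, and consider the path of homomorphisms
\[
B\to C([0,1],B)\subseteq B\otimes\Ot,\qquad b\mapsto\big(s\mapsto\beta_{c(ts)}(b)\big),\qquad t\in[0,1].
\]
It starts at $\id\otimes1$. At $t=1$ the image of a non-zero $b$ is non-zero in every fibre of $B\otimes\Ot$ over the base, and so is full. By Theorem~\ref{thm:uniq} this last homomorphism is homotopic to $1\otimes\iota$, where $\iota\colon B\to\Ot$ is a unital embedding.

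Now let $B_0,\dots,B_k$ be as in Definition~\ref{def:D}, and use a separate tensor factor $\Ot$ for each of them. Run the homotopies for $B_1,\dots,B_k$ simultaneously, keeping $B_0$ fixed. They map $t_iB_i$ into the closure of $t_i(B_i\otimes\Ot)$, and hence $D_r$ into $D_r\otimes\Ot^{\otimes(k+1)}$. At the end we have an injective homomorphism into $B_0\otimes\Ot^{\otimes k}$. Follow it by the homotopy for $B_0$, and identify $\Ot^{\otimes(k+1)}$ with $\Ot$.
\end{proof}

\begin{lem}\label{lem:h}
There is a path of unital homomorphisms $h_t\colon R\to\Oi\otimes D$, $t\in[0,1]$, such that $h_0=\bar\rho$, $h_1$ is full, and $h_t(R_r)\subseteq\Oi\otimes D_{\le r}$ for all $t$ and $r$.
\end{lem}

\begin{proof}
Take the tensor product of the homotopies in Lemmas~\ref{lem:homM} and~\ref{lem:homD}, and identify $\Ot^{\otimes\infty}$ with $\Ot$. This gives a path $h_t'\colon R\to\Oi\otimes D\otimes\Ot$ from $\bar\rho\otimes1$ to an injective homomorphism into $\Oi\otimes1\otimes\Ot$. It maps $R_r$ into $\Oi\otimes D_{\le r}\otimes\Ot$.

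The projection $q=1-s_1s_1^*$ has class zero in $K_0(\Oi)$, so $\Ot$ embeds unitally into $q\Oi q$. Put
\[
h_t''(x)=h_t'(x)+\bar\rho(x)\otimes(1-q)\ \in\ \Oi\otimes D\otimes\Oi .
\]
Then $h_0''=\bar\rho\otimes1$. For non-zero positive $x$, the element $h_1''(x)$ dominates a non-zero positive element of the simple unital subalgebra $\Oi\otimes1\otimes\Oi$. So $h_1''$ is full.

Compose $h_t''$ with an isomorphism $\Oi\otimes\Oi\to\Oi$ on the outer factors. The resulting path starts at $(\varphi\otimes\id)\circ\bar\rho$ for a unital endomorphism $\varphi$ of $\Oi$. Since $\C\to\Oi$ is a $KK$-equivalence, Theorem~\ref{thm:uniq} shows that $\varphi$ is homotopic to the identity. Concatenating the two paths completes the proof.
\end{proof}

\noindent The next proposition lifts this homotopy approximately; compare \cite{Vo,CS,Sh}.

\begin{prop}\label{prop:approx}
For every compact set $X\subseteq R$ and every $\ep>0$, there is a path $\Phi^s\colon R\to R$, $s\in[0,1]$, of $(X,\ep)$-multiplicative ucp maps such that
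\[
\Phi^0=\id,\qquad\bar\rho\circ\Phi^1=h_1,\qquad\Phi^s(R_r)\subseteq R_r\quad\text{for all $s$ and $r$.}
\]
In particular, $\Phi^1$ is completely isometric.
\end{prop}

\begin{proof}
The Choi--Effros theorem gives a ucp right inverse $\ell\colon\Oi\to M$ of $\rho$. Put $\Lambda_t=(\ell\otimes\id)\circ h_t$. Let $\{e_n\}$ be an approximate unit of $I$ that is quasicentral in $M$, and put $d_n=(1-e_n)\otimes1$. For an integer $K$, let $f_0,\dots,f_K$ be the piecewise linear partition of unity on $[0,1]$ with $f_k(j/K)=\delta_{jk}$. Define
\[
\Xi_n^s(x)=f_0(d_n)^{1/2}xf_0(d_n)^{1/2}+\sum_{k=1}^Kf_k(d_n)^{1/2}\Lambda_{sk/K}(x)f_k(d_n)^{1/2}.
\]
These maps are ucp and preserve each $R_r$. Since $\bar\rho(d_n)=1$, we have $\bar\rho\circ\Xi_n^1=h_1$.

Let $R_\infty=\ell^\infty(R)/c_0(R)$. By quasicentrality, $f\otimes x\mapsto(f(d_n)x)_n$ defines a homomorphism $\Pi\colon C([0,1],R)\to R_\infty$. It vanishes on $C_0((0,1],I\otimes D)$, so
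\begin{equation}\label{eq:Pi}
\|\Pi(F)\|\le\max\Big\{\|F(0)\|,\ \sup_t\|\bar\rho(F(t))\|\Big\}.
\end{equation}
The sequence $(\Xi_n^s(x))_n$ represents $\Pi(F_x^s)$, where
\[
F_x^s(t)=f_0(t)x+\sum_{k=1}^Kf_k(t)\Lambda_{sk/K}(x).
\]
Here $F_x^s(0)=x$. Moreover $\bar\rho(F_x^s(t))\to h_{st}(x)$ as $K\to\infty$, uniformly in $s$, in $t$, and in $x$ from a compact set. By \eqref{eq:Pi} we can fix $K$ so that
\[
\limsup_n\|\Xi_n^s(xx')-\Xi_n^s(x)\Xi_n^s(x')\|\le\ep/2\qquad(s\in[0,1],\ x,x'\in X).
\]
The expressions on the left are equicontinuous functions of $(s,x,x')$. So for large $n$ all the maps $\Xi_n^s$ are $(X,\ep)$-multiplicative.

Applying \eqref{eq:Pi} to $F_x^0-x$ shows that $\Xi_n^0\to\id$ pointwise, and hence uniformly on compact sets. For large $n$, the line segment from $\id$ to $\Xi_n^0$ therefore consists of $(X,\ep)$-multiplicative maps too. Follow this segment by the path $\Xi_n^s$. The last assertion holds because $h_1$ is an injective homomorphism.
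\end{proof}

\section{The Corona Factorization Property and simple $C^*$-algebras}\label{sec:main}

\noindent We now iterate Proposition~\ref{prop:approx}, and then verify the properties of the limit in four lemmas.

Fix a dense sequence $\{x^{(i)}\}$ in $R$. Fix also a sequence $\{y^{(i)}\}$ in $\bigcup_rM_\infty(R_r)^+$ that contains a dense subset of each $M_k(R)^+$. By Lemma~\ref{lem:M} there is $V\in M_{3,6}(R)$ with $V^*V=1_6$.

For $n=1,2,\dots$ we choose first a compact set $X_n\subseteq R$ and a number $\ep_n>0$, and then a path $\Phi_n^s$ as in Proposition~\ref{prop:approx} for $(X_n,\ep_n)$. Write
\[
\Phi_{n,j}=\Phi_{n-1}^1\circ\cdots\circ\Phi_j^1,\qquad\Phi_{n,n}=\id,\qquad\mathcal{Y}_n=\{\Phi_{n,j}(y^{(i)}):i,j\le n\}.
\]
We choose $X_n$ and $\ep_n$ so that the following hold.
\begin{itemize}
\item[(a)] $X_1$ contains the entries of $V$ and $V^*$, and $\ep_1\le1/40$.
\item[(b)] $X_n$ contains $\Phi_{n,j}(x^{(i)})$ for $i,j\le n$. If $n>1$, then it contains $\Phi_{n-1}^s(X_{n-1})$ for all $s$, and $\ep_n\le\ep_{n-1}/2$.
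\item[(c)] Let $\Phi$ be any $(X_n,2\ep_n)$-multiplicative ucp map from $R$ into a unital \Cs. If $y$ is a direct sum of at most $n$ elements of $\mathcal{Y}_n$, repetitions allowed, and $1\precsim(y-3)_+$, then $1\precsim(\Phi(y)-3)_+$. If $y\in\mathcal{Y}_n$ and $(y-3)_+$ is full, then $(\Phi(y)-3)_+$ is full.
\end{itemize}
Condition (c) is arranged by finitely many applications of Lemma~\ref{lem:robust}; for its second part, apply the lemma to a direct sum of copies of $y$. By (b), for all $n\ge j$ and all choices of parameters,
\begin{equation}\label{eq:mult}
\Phi_n^{s_n}\circ\cdots\circ\Phi_j^{s_j}\ \text{ is $(X_j,2\ep_j)$-multiplicative.}
\end{equation}

Let $\Phi_{\infty,j}(x)\in R_\infty=\ell^\infty(R)/c_0(R)$ be the class of $(\Phi_{n,j}(x))_{n\ge j}$. The maps $\Phi_{\infty,j}$ are unital complete order embeddings, they are $(X_j,2\ep_j)$-multiplicative, and their ranges increase. Put
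\[
A=\overline{\bigcup_j\Phi_{\infty,j}(R)}\subseteq R_\infty .
\]
The sets $\Phi_{\infty,j}(X_j)$ increase and have dense union in $A$. As $\ep_j\to0$, it follows that $A$ is closed under multiplication. So $A$ is a separable unital \Cs. Since the $\Phi_{\infty,j}$ are unital complete order embeddings, every element of $M_k(A)^+$ is a limit of elements $\Phi_{\infty,j}(y^{(i)})$ with $y^{(i)}\in M_k(R)^+$.

\begin{lem}\label{lem:simple}
The algebra $A$ is nuclear and simple.
\end{lem}

\begin{proof}
As $R$ is nuclear, its identity map is approximated on any finite set by a composition of ucp maps $\varphi\colon R\to M_k$ and $\varphi'\colon M_k\to R$. By Arveson's theorem, $\varphi\circ\Phi_{\infty,j}^{-1}$ extends to a ucp map $A\to M_k$. Its composition with $\Phi_{\infty,j}\circ\varphi'$ approximates $\id_A$ on the image of the finite set. So $A$ is nuclear.

Let $a\in A^+$ have norm $5$. Choose $y=y^{(i)}\in R^+$ and $j$ with $\|a-\Phi_{\infty,j}(y)\|<1$. Then $\|y\|>4$. For $n>\max\{i,j\}$, the element
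\[
\bar\rho\big((\Phi_{n,j}(y)-3)_+\big)=h_1\big((\Phi_{n-1,j}(y)-3)_+\big)
\]
is full, because $h_1$ is full and $\Phi_{n-1,j}$ is isometric. By Lemma~\ref{lem:full}, $(\Phi_{n,j}(y)-3)_+$ is full in $R$. Condition (c), applied to $\Phi_{\infty,n}\colon R\to A$, shows that $(\Phi_{\infty,j}(y)-3)_+$ is full in $A$. By \eqref{eq:cut} this element is Cuntz dominated by $a$, so $a$ is full.
\end{proof}

\begin{lem}\label{lem:fin}
The algebra $A$ is finite, and $M_3(A)$ is properly infinite.
\end{lem}

\begin{proof}
An infinite projection in a simple \Cs{} is properly infinite, see \cite[Proposition 2.1]{Ro}. So if $A$ were infinite, there would be $v\in M_{1,2}(R_\infty)$ with $v^*v=1_2$. A sequence $v_n\in M_{1,2}(R)$ representing $v$ would have $v_n^*v_n$ invertible for large $n$. This contradicts Proposition~\ref{prop:finite}.

By (a), the matrix $V'=\Phi_{\infty,1}(V)\in M_{3,6}(A)$ satisfies $\|V'^*V'-1_6\|\le6\cdot3\cdot2\ep_1<1$. Hence $6\la1\ra\le3\la1\ra$ in $\Cu(A)$.
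\end{proof}

\begin{lem}\label{lem:CFP}
The algebra $A$ has the Corona Factorization Property.
\end{lem}

\begin{proof}
We use Lemma~\ref{lem:crit}. Let $m$ be a power of $2$, and let $a_1,a_2,\dots$ be $m$-full in $A$. After rescaling, each $(a_k-4)_+$ is $m$-full. Choose $a_k'=\Phi_{\infty,j_k}(y_k)$, with $y_k$ taken from the sequence $\{y^{(i)}\}$, such that $\|a_k-a_k'\|<1$. By \eqref{eq:cut},
\[
(a_k-4)_+\precsim(a_k'-3)_+\precsim a_k .
\]
So there is a column $v_k$ over $A$ for which $v_k^*(a_k'-3)_+^{\oplus m}v_k$ is invertible. After a small perturbation, $v_k=\Phi_{\infty,j_k'}(v_k')$, where $v_k'$ and $y_k$ both have their entries in some $R_{r_k}$.

Put $y_{k,n}=(\Phi_{n,j_k}(y_k)-3)_+$. The sequence $(y_{k,n})_n$ represents $(a_k'-3)_+$. Therefore
\[
\Phi_{n,j_k'}(v_k')^*\,y_{k,n}^{\oplus m}\,\Phi_{n,j_k'}(v_k')
\]
is invertible for large $n$. The connecting maps preserve $R_{r_k}$, so all three factors have their entries in $R_{r_k}$. Thus $y_{k,n}$ is $m$-full in $R_{r_k}$ for all large $n$.

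Choose $r>\max\{r_1,\dots,r_m\}$ with $2^r\ge m$, and let $K=K(m,r)$. This number does not depend on $n$. Apply Proposition~\ref{prop:slice} with $C=R_{r-1}$ and $C'=\bigotimes_{r'>r}D_{r'}$. It gives
\[
1\precsim y_{1,n}\oplus\cdots\oplus y_{K,n}\quad\text{in }R
\]
for all large $n$. Take such an $n\ge K$, so large that $\Phi_{n,j_k}(y_k)\in\mathcal{Y}_n$ for all $k\le K$. Then (c) gives
\[
1\precsim(a_1'-3)_+\oplus\cdots\oplus(a_K'-3)_+\precsim a_1\oplus\cdots\oplus a_K\quad\text{in }A. \qedhere
\]
\end{proof}

\noindent The last lemma uses a telescope argument of the kind familiar from shape theory, see \cite{Da}. We refer to \cite[Section 25]{Bl} for $E$-theory.

\begin{lem}\label{lem:UCT}
The algebra $A$ satisfies the UCT.
\end{lem}

\begin{proof}
For $t=n+s$, with $n\ge1$ an integer and $s\in[0,1]$, define
\[
\alpha_t=\Phi_{\infty,n+1}\circ\Phi_n^{1-s},\qquad\beta_t(\Phi_{\infty,j}(x))=\Phi_n^s(\Phi_{n,j}(x))\quad(n\ge j).
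\]
These are continuous in $t$. By (b) and \eqref{eq:mult}, $\alpha$ is an asymptotic morphism from $R$ to $A$. The formula for $\beta$ extends to a self-adjoint linear contraction
\[
\beta\colon A\to C_b([1,\infty),R)/C_0([1,\infty),R).
\]
Let $a=\Phi_{\infty,j}(x)$ and $a'=\Phi_{\infty,j}(x')$, with $x,x'\in X_j$. Comparing $aa'$ with $\Phi_{\infty,j}(xx')$ and using \eqref{eq:mult}, we get
\begin{equation}\label{eq:beta}
\|\beta(aa')-\beta(a)\beta(a')\|\le4\ep_j .
\end{equation}
The same $a$ and $a'$ have such representations for all larger $j$, and elements of this form are dense. So $\beta$ is an asymptotic morphism from $A$ to $R$.

The product of these two classes in $E(A,A)$ is represented by $\alpha_{t'}\circ\beta_t$, where $t'\ge t+1$ is a continuous function of $t$ that grows sufficiently fast. For $t\ge j$ and $n>t'+1$ we have
\begin{equation}\label{eq:comp}
\alpha_{t'}\beta_t(\Phi_{\infty,j}(x))=\Phi_{\infty,n}\circ\Phi_{n-1}^{s_{n-1}(t)}\circ\cdots\circ\Phi_j^{s_j(t)}(x),
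\end{equation}
where $s_k(t)=\min\{1,\max\{0,\,t-k,\,k+1-t'\}\}$. On the right of \eqref{eq:comp}, replace each $s_k(t)$ by $\tau+(1-\tau)s_k(t)$, with $\tau\in[0,1]$. The parameters with $k\le t-1$ or $k\ge t'$ remain equal to $1$. So the result depends only on $\Phi_{\infty,j}(x)$, $t$ and $\tau$, and it is continuous in $(t,\tau)$. The argument for \eqref{eq:beta} applies uniformly in $\tau$, and gives an asymptotic morphism from $A$ to $C([0,1],A)$. At $\tau=1$ it is the identity of $A$.

Since $A$ and $R$ are nuclear, $E$-theory agrees with $KK$-theory here. Thus the identity of $A$ factors through $R$ in $KK$-theory. The algebra $R$ is in the bootstrap class, by Lemma~\ref{lem:M} and because $D$ is an inductive limit of type I algebras. It follows that $KK(A,C)=0$ for every separable $C$ with $K_*(C)=0$. This is equivalent to the UCT for $A$, see \cite[Theorem 23.10.5]{Bl}.
\end{proof}

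\begin{theor}\label{thm:main}
There is a simple, separable, unital, nuclear \Cs{} $A$, satisfying the UCT and having the Corona Factorization Property, such that $A$ is finite and $M_2(A)$ is properly infinite.
\end{theor}

\begin{proof}
Let $A$ be the algebra of Lemmas~\ref{lem:simple}--\ref{lem:UCT}. If $M_2(A)$ is infinite, then it is properly infinite by simplicity, and we are done. Otherwise $M_2(A)$ is finite, while $M_2(M_2(A))=M_4(A)$ is infinite by Lemma~\ref{lem:fin}, and hence properly infinite. In that case replace $A$ by $M_2(A)$, which has all the other listed properties as well.
\end{proof}

\begin{corol}
A simple nuclear \Cs{} with the Corona Factorization Property can be neither stably finite nor purely infinite. For Cuntz semigroups of simple, separable, unital, nuclear \Cs s, neither the Corona Factorization Property nor the strong Corona Factorization Property of \cite{OPR} implies \textup{(Q)}.
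\end{corol}

\begin{proof}
Let $A$ be as in Theorem~\ref{thm:main}; it proves the first statement. As $A$ is simple, $\Cu(A)$ has both semigroup properties by \cite[Theorems 5.11 and 5.13]{OPR}. The element $u=\la1_A\ra$ satisfies $2u=\infty$ and $u\ne\infty$.
\end{proof}

\begin{rema}
In Lemma~\ref{lem:CFP} the number $K$ of summands depends on $m$ and on the first $m$ terms of the sequence. We do not know whether a bound depending on $m$ alone would force a simple unital \Cs{} to be stably finite or purely infinite.
\end{rema}

\end{document}
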